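\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}[1]{\langle #1\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\distance}{d}

\begin{document}

\title{Cyclic codes of high rate and distance $n/\exp(O((\log\log\log n)^6))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
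It is proved that over every finite field there is a sequence of cyclic codes whose rate tends to one and whose minimum distance is at least $n/\exp(C(\log\log\log n)^6)$, where $n$ is the length and $C$ is an absolute constant. At a fixed rate, BCH codes reach the order $n/\log n$, and a conditional construction of Berlekamp and Justesen reaches $n/\sqrt{\log n}$. The new bound is unconditional, and it carries over to skew cyclic codes. The proof rests on a rank inequality for cyclotomic cosets and on a counting argument for codewords on a product of two cyclic groups.
\end{abstract}

\maketitle

\section{Introduction}

A cyclic code is determined by its set of zeros, and much of the theory of these codes aims at choosing the zeros so that the minimum distance is provably large. The first result of this kind is the BCH bound \cite{BRC,Hoc}. It was refined by Hartmann and Tzeng \cite{HT}, by Roos \cite{Roos}, and by van Lint and Wilson \cite{vLW}. The same programme has been carried out for the skew cyclic codes of Boucher, Geiselmann and Ulmer \cite{BGU}, up to the skew Roos bound of Alfarano, Lobillo and Neri \cite{ALN}. This last bound also holds for the rank distance. Hence, over a fixed field, it never exceeds the order of the underlying automorphism.

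Behind all these bounds lies the question of how large the distance of a long cyclic code can be when the field and the rate are fixed. Lin and Weldon \cite{LW} showed that the relative distance of long BCH codes tends to zero, and Berlekamp \cite{Ber} showed that the distance of primitive binary BCH codes of fixed rate has order $n/\log n$. Whether some family of cyclic codes has positive rate and linear distance is a long-standing open problem, see \cite[Problem 9.2]{MS} and \cite{MPW}. The answer is negative for several classes of codes \cite{Berman,BSS}, and it would be positive under a conjectural uncertainty principle \cite{EKL}; see also \cite{BS}. In 1974, Berlekamp and Justesen \cite{BJ} obtained binary cyclic codes of any rate below $1/2$ with distance of order $n/\sqrt{\log n}$. Their family is infinite under a hypothesis of the type of Artin's primitive root conjecture. We know of no better estimate in the literature.

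In this paper we prove the following result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every prime power $q$ there is a sequence of cyclic codes $\C$ over $\F_q$, of lengths $n\to\infty$, such that
\[
\frac{\dim\C}{n}\to1\qquad\text{and}\qquad \distance_H(\C)\geq\frac{n}{\exp\big(C(\log\log\log n)^6\big)}.
\]
\end{theorem}

The denominator is quasi-polynomial in $\log\log n$. In particular, it is eventually smaller than $\exp((\log\log n)^c)$ for every $c>0$. The theorem does not decide whether linear distance is possible.

The BCH bound loses a factor $\log n$ because each prescribed zero brings its whole cyclotomic coset with it. We spread the size of the cosets over many cyclic groups, on which the Frobenius automorphism acts with distinct prime orders, and we choose most of the zeros at random. The proof then has two parts. First, we show that such a random code corrects any \emph{fixed} erasure pattern of small density, with a very small probability of failure. Second, we pass from fixed patterns to all codewords. For a word on a product of two groups, we look at the factor on which it has fewer frequencies. The projection of its support to that factor has a short description, and the frequencies on the other factor supply enough independent random codes for a union bound.

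Several ingredients come from earlier work. The cyclic concatenation is the one of \cite{BJ}. The use of Dirichlet's approximation theorem to count roots of sparse polynomials appears in \cite{CFK,BCR}, regular Bohr sets are due to Bourgain \cite{Bou}, and we use the robustness of a majority vote as in \cite{BL}. Our rank inequality has the shape of a subspace design condition \cite{GK}, and our amplification of erasure probabilities recalls the iterated codes of Elias \cite{Eli}.

Section \ref{sec:spectra} collects notation and standard facts. Section \ref{sec:levels} introduces the groups and the deterministic part of the set of zeros. The rank inequality is proved in Section \ref{sec:rank}, and it is applied to a fixed erasure pattern in Section \ref{sec:erasures}. Section \ref{sec:distance} contains the counting argument, the proof of Theorem \ref{thm:main} and its skew version. Open problems are listed in Section \ref{sec:conclusion}.

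\section{Cyclic codes and their spectra}\label{sec:spectra}

Throughout, $q$ is fixed, $\F$ is an algebraic closure of $\F_q$, and logarithms are natural. The \emph{density} of a subset $A$ of a finite group $G$ is $|A|/|G|$.

Let $n$ be coprime to $q$, let $G=\Z_n$, and let $\omega\in\F$ have order $n$. A \emph{word} on $G$ is a function $f:G\to\F$. It has a unique expansion
\[
f(x)=\sum_{j\in G}\hat f(j)\,\omega^{jx}.
\]
The \emph{spectrum} $\spec f$ is the set of \emph{frequencies} $j$ with $\hat f(j)\neq0$, and $\wt(f)$ is the density of the support of $f$. For a space $E$ of words, $\spec E$ is the union of their spectra. The \emph{part} of $f$ on $X\subseteq G$ is obtained by keeping the terms with $j\in X$. We write $\F^A$ for the space of words supported in $A$, and $\C(S)$ for the space of words with spectrum in $S$. Finally, $\delta(S)$ is the least value of $\wt(f)$ over the nonzero $f\in\C(S)$. If $c$ is a unit of $\Z_n$, then $\delta(cS)=\delta(S)$.

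A set $S$ is \emph{$Q$-closed} if $QS=S$. If $S$ is $q$-closed, the $\F_q$-valued words of $\C(S)$ form a cyclic code of dimension $|S|$ and distance at least $n\delta(S)$. Up to sign, $S$ is the complement of its defining set.

\begin{lemma}\label{lem:bch}
If the spectrum of a nonzero word misses $t$ consecutive residues, the word has more than $t$ nonzero entries. Moreover, if $E\subseteq\F^A$ is a subspace and $A$ has density $a$, then $\dim E\leq a\,|\spec E|$.
\end{lemma}

\begin{proof}
The first claim is the BCH bound. It implies that any interval of $|A|$ residues contains at least $\dim E$ elements of $\spec E$. Averaging over all such intervals gives the second claim.
\end{proof}

For coprime $n_1,n_2$ we identify $\Z_{n_1n_2}$ with $\Z_{n_1}\times\Z_{n_2}$, and we take $\omega=\omega_1\omega_2$. A word can then be written as $f(x,y)=\sum_\chi\omega_1^{\chi x}f_\chi(y)$. We call the words $f_\chi$ its \emph{components} and the words $f(\cdot,y)$ its \emph{slices}. The spectrum of $f(\cdot,y)$ is $\{\chi\mid f_\chi(y)\neq0\}$. The next lemma is the concatenation of \cite{BJ} in this notation.

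\begin{lemma}\label{lem:concat}
Let $Q$ be a power of $q$. Let $S_1\subseteq\Z_{n_1}$ be a union of orbits of size $r$ under multiplication by $Q$, and let $S_2\subseteq\Z_{n_2}$ be $Q^r$-closed. Then there is a $Q$-closed set $S\subseteq\Z_{n_1n_2}$ with $|S|=|S_1||S_2|$ and $\delta(S)\geq\delta(S_1)\delta(S_2)$.
\end{lemma}

\begin{proof}
Let $S$ consist of the pairs $(Q^t\chi,Q^tj)$, where $0\leq t<r$, $j\in S_2$, and $\chi$ runs over representatives of the orbits in $S_1$. A nonzero $f\in\C(S)$ has a nonzero component, which lies in some $\C(Q^tS_2)$. So a proportion at least $\delta(S_2)$ of its slices are nonzero, and they lie in $\C(S_1)$.
\end{proof}

We will often use the following linear algebra. Let $E$ be a subspace of an ordered direct sum $\bigoplus_tX_t$. Its $t$-th \emph{graded piece} $E^{(t)}\subseteq X_t$ consists of the $t$-th entries of those vectors of $E$ whose earlier entries vanish. For any linear maps $\phi_t$ defined on $X_t$, triangularity gives
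\begin{equation}\label{eq:graded}
\dim E=\sum_t\dim E^{(t)},\qquad \dim\Big(\bigoplus_t\phi_t\Big)(E)\geq\sum_t\dim\phi_t(E^{(t)}).
\end{equation}
When every $X_t$ is $\F$, the indices $t$ with $E^{(t)}\neq0$ are the \emph{leading positions} of $E$. There are $\dim E$ of them.

\section{Levels and sectors}\label{sec:levels}

For a positive integer $t$, let $N(t)$ be the largest divisor of the cyclotomic value $\Phi_t(q)$ which is coprime to $t$.

\begin{lemma}\label{lem:arith}
Let $t$ be large. Then $N(t)$ divides $q^t-1$, and $q$ has order $t$ modulo every prime factor of $N(t)$. Moreover $\log N(t)\geq\sqrt t$, and the non-units of $\Z_{N(t)}$ have density at most $t^{-1/2}$.
\end{lemma}

\begin{proof}
The first sentence and the inequality $N(t)\geq\Phi_t(q)/t$ are classical \cite{BV}. Since $\Phi_t(q)\geq q^{\varphi(t)}\prod_{d\geq1}(1-2^{-d})$, the lower bound follows. There are at most $t\log_2q$ prime factors, all congruent to $1$ modulo $t$. So the sum of their reciprocals is at most $(1+\log(t\log_2q))/t$.
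\end{proof}

From now on, and until Theorem \ref{thm:layer}, $s$ is an integer which is sufficiently large in terms of $q$. We put $Q=q^s$, $m=\log s$, and
\begin{equation}\label{eq:param}
k=\lceil5\log m\rceil,\quad h=\lceil m^{10k}\rceil,\quad D=\Big\lfloor\frac{m}{100\log h}\Big\rfloor,\quad L=s^{1/10},\quad \eps=m^{-4},\quad \eta=h^{-1/2}.
\end{equation}
Thus $\log h$ has order $(\log m)^2$, every fixed power of $m$ is $o(h)$, every fixed power of $h$ is $o(L)$, and $h^{7D}\leq L$.

Let $\ell_1,\dots,\ell_b$ be the primes up to $D$, so that $b\leq D\leq m$. By Chebyshev's estimates, their product $r$ satisfies $e^{D/2}\leq r\leq4^D\leq s$. We call the indices $1,\dots,b$ \emph{levels}. Put $n_i=N(s\ell_i)$, and let $\Gamma_i$ be the group generated by $Q$ modulo $n_i$. The $n_i$ are odd and pairwise coprime, and their prime factors exceed $s$. The group $\Gamma_i$ has order $\ell_i$, and the difference of two distinct elements of $\Gamma_i$ is a unit.

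For a set $I$ of levels, put $G_I=\prod_{i\in I}\Z_{n_i}$ and $\Gamma_I=\prod_{i\in I}\Gamma_i$. Note that $|G_I|\leq e^{s^2}$. Since the $\ell_i$ are distinct primes, $Q$ generates $\Gamma_I$. Hence the $Q$-closed subsets of $G_I$ are the unions of $\Gamma_I$-orbits, and we call them \emph{invariant}.

The numbers $n_i$ may have rather small prime factors. The next lemma chooses representatives of the orbits in a way that is insensitive to small subgroups.

\begin{lemma}\label{lem:sectors}
For every level $i$ there is a set $R_i$ of units of $\Z_{n_i}$ such that the sets $\gamma R_i$, for $\gamma\in\Gamma_i$, are pairwise disjoint, and their union $\Omega_i$ has the following properties.
\begin{enumerate}
\item[(a)] $\Omega_i$ has density at least $1-2m^{-3}$, and $\delta(\Omega_i)\geq\eps$.
\item[(b)] Two elements of $\Omega_i$ whose difference has additive order at most $e^L$ lie in the same set $\gamma R_i$.
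\end{enumerate}
\end{lemma}

\begin{proof}
We omit the index $i$. For each prime $p\mid n$, fix representatives of the orbits of $\Gamma$ on $\Z_p\setminus\{0\}$. Given a unit $j$, we say that $p$ \emph{votes} for $\gamma$ if $\gamma^{-1}j$ is a representative modulo $p$. For a uniformly random unit, the votes are independent and uniform in $\Gamma$.

Suppose that $n$ is divisible by a power of a prime $p$ which exceeds $e^L$. Then every element of order at most $e^L$ is divisible by $p$, and we let $R$ be the set of units for which $p$ votes for $1$.

Otherwise, $n$ has at least $(\log n)/L\geq s^{2/5}$ distinct prime factors. Let $R$ be the set of units for which $1$ beats every other element of $\Gamma$ by more than $2L$ votes. Adding an element of order at most $e^L$ changes at most $L$ votes, so (b) holds. The difference between the scores of two elements of $\Gamma$ is a lazy random walk, which takes any given value with probability $O(\ell^{1/2}s^{-1/5})$. Hence the proportion of units outside $\Gamma R$ is $O(m^3s^{-1/10})$.

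In both cases, we finally discard the orbits which meet $\{1,\dots,\lfloor\eps n\rfloor\}$. They have density at most $\ell\eps\leq m^{-3}$, and (a) follows from Lemmas \ref{lem:bch} and \ref{lem:arith}.
\end{proof}

Put $R_I=\prod_{i\in I}R_i$ and $\Omega_I=\prod_{i\in I}\Omega_i$. The sets $\gamma R_I$, for $\gamma\in\Gamma_I$, are the \emph{sectors} of $\Omega_I$.

\begin{lemma}\label{lem:separation}
Let $i$ be a level and let $\kappa\geq1$ be an integer with $h^\kappa\leq e^L$. Suppose that $X\subseteq\Omega_i$, viewed inside $[0,n_i)$, is covered by $\kappa$ real intervals of length $n_i/h^{\kappa+1}$. Then there is a subgroup $\Lambda$ of $\Z_{n_i}$ with the following properties.
\begin{enumerate}
\item[(a)] Every coset of $\Lambda$ meets at most one sector.
\item[(b)] For every $A\subseteq\Z_{n_i}$ there is a set $A^+$ with $|A^+|\leq|A|/(1-4/h)$ such that, for all $f\in\F^A\cap\C(X)$, the part of $f$ on any coset of $\Lambda$ is supported in $A^+$.
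\end{enumerate}
\end{lemma}

\begin{proof}
Write $n=n_i$, and let $\res{x}$ be the representative of $x\in\Z_n$ in $(-n/2,n/2)$. Apply Dirichlet's theorem to the left endpoints of the intervals. We get an integer $1\leq c\leq h^\kappa$ such that $|\res{cj}|\leq2n/h$ for all $j\in X$. The subgroup $\Lambda=\{j\mid cj=0\}$ has order $g=\gcd(c,n)\leq e^L$, so (a) follows from Lemma \ref{lem:sectors}.

Let $f^v$ be the part of $f$ on $\{j\mid\res{cj}=v\}$. Then
\[
f(x+cy)=\sum_vf^v(x)\,\omega^{vy},
\]
where $v$ runs over the multiples of $g$ with $|v|\leq2n/h$. If some $f^v(x)$ is nonzero, this Laurent polynomial in $\omega^{gy}$ vanishes for at most $4n/(gh)$ of the $n/g$ values of $y$. So we can take as $A^+$ the union of the cosets of $c\Z_n$ in which $A$ has relative density at least $1-4/h$.
\end{proof}

We can now fix the deterministic part of our set of frequencies. Let $I$ be an interval of levels. By averaging, some interval of $\lfloor\eps|G_I|\rfloor$ consecutive residues of the cyclic group $G_I$ contains at most $\eps|R_I|$ elements of $R_I$. Let $\Sigma_I$ be obtained from $\Omega_I$ by removing the orbits of these elements. By the BCH bound,
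\begin{equation}\label{eq:pure}
\wt(f)\geq\eps\quad\text{for every nonzero $f\in\C(\Sigma_I)$ whose spectrum lies in a single sector.}
\end{equation}
For an interval $V$ of levels, let
\[
\Theta_V=\{j\in G_V\mid j_I\in\Sigma_I\text{ for every interval }I\subseteq V\},
\]
where $j_I$ is the projection of $j$ to $G_I$. This is an invariant subset of $\Omega_V$, of density at least $1-2bm^{-3}-b^2\eps\geq1-3m^{-2}$.

\section{A rank inequality for cyclotomic cosets}\label{sec:rank}

For a subspace $E\subseteq\C(\Omega_I)$ and an orbit $O\subseteq\Omega_I$, let $E_O=\{\hat f|_O\mid f\in E\}$. We put
\[
u(E)=\sum_O\dim E_O .
\]
If $E\subseteq\F^A$ and $A$ has density $a$, Lemma \ref{lem:bch} gives $\dim E\leq a|\Gamma_I|u(E)$. The aim of this section is to remove the factor $|\Gamma_I|$. We start with a single level, and we omit its index. For $x\in\Z_n$ put
\[
\|x\|=\max_{\gamma\in\Gamma}|\res{\gamma x}|/n,\qquad B(\rho)=\{x\in\Z_n\mid\|x\|\leq\rho\}.
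\]

\begin{lemma}\label{lem:bohr}
There are a set $B_1=B(\rho)$ and an element $\beta_0\in\Z_n$ with the following properties.
\begin{enumerate}
\item[(a)] $|B_1|\geq h^{-3D}n$, and $B_1$ has relative density at most $(1+h^{-2})|B_1|/n$ in every coset of every nonzero subgroup.
\item[(b)] Every $\beta\in\beta_0+B_1$ satisfies $\|\beta\|\leq1/h$. The integers $\res{\gamma\beta}$, for $\gamma\in\Gamma$, are distinct, and their relative order does not depend on $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be a nonzero subgroup. We claim that every $\xi\in\mathbb R^\Gamma$ with coordinate sum zero is within $h^{-6}$ of a vector $(\gamma v/n)_\gamma$ with $v\in\Lambda$, coordinatewise and modulo $1$.

Since $|\Lambda|>s>(\ell h^6)^\ell$, the pigeonhole principle gives a nonzero $v_0\in\Lambda$ with $\|v_0\|\leq1/(\ell h^6)$. We have $\sum_\gamma\gamma=0$ in $\Z_n$. Hence the coordinate sum of the nonzero rational vector $(\res{\gamma v_0}/n)_\gamma$ is an integer, and so it is zero. As $\ell$ is prime, the rational vectors with sum zero form an irreducible $\Gamma$-module. Therefore $\xi$ is a real combination of the $\ell$ cyclic shifts of this vector. Rounding the coefficients to integers proves the claim. In particular, every coset of $\Lambda$ meets $B(h^{-6})$.

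The pigeonhole principle also gives $|B(h^{-3})|\geq h^{-3\ell}n$. Increasing the radius $h^3$ times by $h^{-6}$, we find $\rho\in[h^{-3},2h^{-3}]$ with $|B(\rho+h^{-6})|\leq(1+h^{-2})|B(\rho)|$. Any two cosets of $\Lambda$ differ by an element of $B(h^{-6})$, so
\[
|(x+\Lambda)\cap B(\rho)|\leq|(x'+\Lambda)\cap B(\rho+h^{-6})|\quad\text{for all }x,x'.
\]
Averaging over $x'$ gives (a). For (b), obtain $\beta_0$ from the claim, with $\Lambda=\Z_n$ and with $\xi$ having the coordinates $(t-\frac{\ell+1}{2})/(h\ell)$, for $1\leq t\leq\ell$.
\end{proof}

\begin{proposition}\label{prop:onelevel}
Let $i$ be a level, let $A\subseteq\Z_{n_i}$ have density $a$, and let $E$ be a subspace of $\F^A\cap\C(\Omega_i)$. Then $\dim E\leq(a+\eta)\,u(E)$.
\end{proposition}

\begin{proof}
Write $u=u(E)$, and assume that $E\neq0$.

Suppose first that $u<h^{4D}$. Then $\kappa=|\spec E|\leq Dh^{4D}$, so Lemma \ref{lem:separation} applies to $X=\spec E$. Decompose the words of $E$ into their parts on the cosets of $\Lambda$. The graded pieces $E^{(v)}$ are supported in $A^+$, and Lemma \ref{lem:bch} gives
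\[
\dim E\leq(a+5/h)\sum_v|\spec E^{(v)}|.
\]
An orbit $O\subseteq\Omega$ meets each coset at most once. So \eqref{eq:graded} gives $\dim E_O\geq\sum_v|O\cap\spec E^{(v)}|$, and the claim follows by summing over $O$.

Suppose now that $u\geq h^{4D}$. We will order the frequencies by a $\Gamma$-invariant function. A small translation of the spectrum will then decide which elements of an orbit come first, without changing the leading positions of $\F^A$.

\emph{Step 1: orders on the orbits.} Let $B=\Gamma\beta_0+B_1$, which is an invariant set. By Lemma \ref{lem:bohr}(b), it is a disjoint union of $\ell$ translates of $B_1$. A pair $(j,\beta)\in\Omega\times B$ defines an order on $O=\Gamma j$, by giving $\gamma j$ the value $\res{\gamma^{-1}\beta}$. Let $F_j$ be the set of $\beta\in B$ for which $j$ is a leading position of $E_O$ in this order. Then $F_j$ is a union of some of the $\ell$ translates. The $\ell$ pairs $(\gamma j,\gamma^{-1}\beta)$ define the same order on $O$, and hence
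\[
\sum_{j\in\Omega}|F_j|=|B|u .
\]

\emph{Step 2: a second moment.} For $c,x\in\Z_n$ let $M_c(x)=|\{j\in\Omega\mid x-cj\in F_j\}|$. Its mean over $x$ is $M=|B|u/n$, and $M\geq h^D\geq h^2$. If $j\neq j'$ and $c$ is uniform in $\Z_n$, then $c(j-j')$ is uniform in a nonzero subgroup. By Lemma \ref{lem:bohr}(a), the expected size of $(cj+F_j)\cap(cj'+F_{j'})$ is at most $(1+h^{-2})|F_j||F_{j'}|/n$. Thus $\sum_xM_c(x)^2$ has expectation at most $(1+h^{-2})nM^2+nM$. The non-units have density at most $s^{-1/2}$. So, for a uniformly random \emph{unit} $c$,
\begin{equation}\label{eq:variance}
\Ex\sum_x\big(M_c(x)-M\big)^2\leq4h^{-2}nM^2 .
\end{equation}

\emph{Step 3: an order on $\Z_n$.} For $x\neq0$, let $\theta(x)$ be the element of $\Gamma$ which minimizes $\res{\theta(x)x}$. Then $\theta(\gamma x)=\theta(x)\gamma^{-1}$. Call $x$ \emph{generic} if the integers $\res{\gamma x}$ have absolute value less than $n/2-n/h$ and differ pairwise by more than $2n/h$. This property depends only on the orbit of $x$, and it fails for at most $3\ell^2n/h$ elements. If $x$ is generic and $y\in B$, then
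\begin{equation}\label{eq:generic}
x+y\neq0,\qquad\theta(x+y)=\theta(x),\qquad\res{\gamma(x+y)}=\res{\gamma x}+\res{\gamma y}\quad\text{for all }\gamma\in\Gamma .
\end{equation}

Choose a unit $c$ and an element $\tau\in\Gamma$ independently and uniformly. For $x\neq0$ put $\gamma_x=\tau\theta(x)$ and $\psi(x)=\res{\gamma_xx}$. Order $\Z_n$ by the values of $\psi$, breaking ties and placing $0$ arbitrarily. To a word $f$ associate the vector which has the entry $\hat f(j)$ in position $cj$. Let $X$ be the set of leading positions of $\F^A$ under this identification, so that $|X|=an$.

Let $y\in B$. Multiplying a word by the character of frequency $c^{-1}y$ preserves its support, and moves the entry $\hat f(j)$ to position $cj+y$. The image of $E$ is a subspace of $\F^A$, so it has $\dim E$ leading positions, all in $X$. If $x=cj+y$ is one of them, then $j$ is a leading position of $E_{\Gamma j}$ for the order induced on $\Gamma j$. In particular, the orbits $O$ for which $cO$ is not generic account for at most $\sum_O\dim E_O$ of these positions, where the sum is over those orbits. Call this sum $u_c$. Since $\Omega$ consists of units, $\Ex\,u_c\leq4\ell^2u/h$.

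If instead $cj$ is generic, then \eqref{eq:generic} gives $x\neq0$ and
\[
\psi(c\gamma j+y)=\res{\gamma_xcj}+\res{\gamma^{-1}\gamma_xy}\quad\text{for all }\gamma\in\Gamma .
\]
So the induced order is the one defined by the pair $(j,\gamma_xy)$. Hence $\gamma_xy=\gamma_xx-\gamma_xcj$ belongs to $F_j$. Summing over $y\in B$, we obtain
\begin{equation}\label{eq:count}
|B|\dim E\leq|B|u_c+\sum_{x\in X\setminus\{0\}}M_{\gamma_xc}(\gamma_xx).
\end{equation}

\emph{Step 4: averaging.} For each fixed $x\neq0$, the element $\gamma_x$ is uniform in $\Gamma$ and independent of $c$. Therefore
\[
\Ex\sum_{x\neq0}\big(M_{\gamma_xc}(\gamma_xx)-M\big)^2=\Ex\sum_{x\neq0}\big(M_c(x)-M\big)^2 .
\]
By \eqref{eq:variance} and the Cauchy--Schwarz inequality, the last sum in \eqref{eq:count} has expectation at most $anM+2nM/h$. As $nM=|B|u$, we conclude that $\dim E\leq(a+2/h+4\ell^2/h)u\leq(a+\eta)u$.
\end{proof}

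The inequality extends to several levels with only an additive loss.

\begin{theorem}\label{thm:rank}
Let $I$ be a nonempty set of levels, let $A\subseteq G_I$ have density $a$, and let $E$ be a subspace of $\F^A\cap\C(\Omega_I)$. Then $\dim E\leq(a+|I|\eta)\,u(E)$.
\end{theorem}

\begin{proof}
We use induction on $|I|$, starting from Proposition \ref{prop:onelevel}. Write $G_I=\Z_{n_i}\times G'$ and $\eta'=(|I|-1)\eta$. List the elements of $G'$ as $y_1,\dots,y_N$, so that the densities $a_t$ of the sets $\{x\mid(x,y_t)\in A\}$ are nonincreasing. Let $E_t$ be the space of words in $E$ supported in $\Z_{n_i}\times\{y_1,\dots,y_t\}$, and let $V_t=\{f(\cdot,y_t)\mid f\in E_t\}$. We claim that, for all $t$,
\begin{equation}\label{eq:partial}
u(V_1)+\dots+u(V_t)\leq(t/N+\eta')\,u(E).
\end{equation}

Fix an orbit $O\subseteq\Omega_i$, and let $W=\{(f_\chi)_{\chi\in O}\mid f\in E_t\}$. The graded pieces of $E_t$ with respect to its slices are $V_t,\dots,V_1$. So \eqref{eq:graded} gives $\sum_{t'\leq t}\dim(V_{t'})_O\leq\dim W$. The graded pieces $W^{(\chi)}$ of $W$ consist of words on $G'$ supported in $\{y_1,\dots,y_t\}$. By induction and by \eqref{eq:graded} again,
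\[
\dim W\leq(t/N+\eta')\sum_{O'}\sum_{\chi\in O}\dim(W^{(\chi)})_{O'}\leq(t/N+\eta')\sum_{O'}\dim E_{O\times O'},
\]
where $O'$ runs over the orbits in $\Omega_{I\setminus\{i\}}$. The sets $O\times O'$ are the orbits in $\Omega_I$, so summing over $O$ proves \eqref{eq:partial}.

Put $c_t=\min(1,a_t+\eta)$ and $c_{N+1}=0$. We have $\dim V_t\leq c_tu(V_t)$ by Proposition \ref{prop:onelevel}. Summation by parts and \eqref{eq:partial} now give
\[
\dim E=\sum_t\dim V_t\leq u(E)\sum_t(c_t-c_{t+1})\Big(\frac tN+\eta'\Big)=u(E)\Big(\frac1N\sum_tc_t+c_1\eta'\Big)\leq(a+\eta+\eta')\,u(E).\qedhere
\]
\end{proof}

For $z>0$, a \emph{$z$-random subset} of $\Omega_I$ is a union of orbits, chosen independently with probability $1-e^{-z}\leq z$.

\begin{corollary}\label{cor:thinning}
Let $A\subseteq G_I$ have density $a$, and let $Z$ be a $z$-random subset of $\Omega_I$. Let $E$ be a space of tuples of words in $\F^A\cap\C(\Omega_I)$, and let $E(Z)$ be the subspace of tuples in which all the spectra miss $Z$. Then
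\[
\Ex\dim E(Z)\leq e^{-z/(a+b\eta)}\dim E .
\]
\end{corollary}

\begin{proof}
By \eqref{eq:graded}, it is enough to treat each graded piece. So we may assume that $E$ consists of single words. Let each orbit join $Z$ at an independent exponential time of mean $1$, and let $\phi(z)$ be the expected dimension of $E(Z)$ at time $z$. Adding an orbit $O$ lowers the dimension by $\dim E(Z)_O$. Hence $\phi'(z)=-\Ex\,u(E(Z))\leq-\phi(z)/(a+b\eta)$, by Theorem \ref{thm:rank}.
\end{proof}

\section{Correcting a fixed erasure pattern}\label{sec:erasures}

The decay in Corollary \ref{cor:thinning} is far too slow for our purposes, because $|G_I|$ is doubly exponential in $m$. In this section we amplify it, using the fact that a word of low weight has a highly branching spectrum.

Put $\lambda_0=m^{3k}$. For $1\leq t\leq k$ define
\[
w_t=\big\lceil\min(\lambda_{t-1},L)^{1/2}\big\rceil,\qquad\lambda_t=\frac{w_t\lambda_{t-1}}2,\qquad\kappa_t=b^kw_t,\qquad P_t=h^{D\kappa_t+1}.
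\]
These numbers satisfy
\begin{equation}\label{eq:treeparam}
h^{D\kappa_t}\leq e^L,\qquad P_t^D\leq e^{\lambda_{t-1}/2},\qquad\lambda_k\geq s^5 .
\end{equation}
Indeed, $D\kappa_t\log h\leq2m^{k+1}L^{1/2}\leq L$, and $D\log P_t\leq4m^{k+2}\lambda_{t-1}^{1/2}\leq\lambda_{t-1}/2$. Moreover, $\log\lambda_t$ is multiplied by at least $4/3$ at each step until it reaches $m/10$, and afterwards it increases by at least $m/30$ at each step. So it exceeds $5m$ after at most $4\log m+150\leq k$ steps.

\begin{definition}
For a level $i$, divide $[0,n_i)$ into $P_t$ intervals of equal length. The \emph{$t$-colour} $\col_t(j)$ of $j\in\Z_{n_i}$ is the set of intervals met by the orbit $\Gamma_ij$. For a sequence $\mathbf i=(i_t,\dots,i_1)\in I^t$ and for $j\in G_I$, put
\[
\col_{\mathbf i}(j)=\big(\col_t(j_{i_t}),\dots,\col_1(j_{i_1})\big).
\]
The only \emph{$0$-tree} is the set containing the empty tuple. A \emph{$t$-tree} is a set $\bigcup_c\{c\}\times\mathcal T_c$, where $c$ runs over $w_t$ distinct $t$-colours and each $\mathcal T_c$ is a $(t-1)$-tree.
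\end{definition}

Colours are constant on orbits, and each level has at most $P_t^D$ different $t$-colours.

\begin{lemma}\label{lem:tree}
Let $I$ be an interval of levels and let $0\leq t\leq k$. If $f\in\C(\Sigma_I)$ is nonzero and $\wt(f)<(\eps/2)^t$, then $\col_{\mathbf i}(\spec f)$ contains a $t$-tree for some $\mathbf i\in I^t$.
\end{lemma}

\begin{proof}
For $t=0$ the conclusion holds for every nonzero $f$. Let $t\geq1$, and start with $g=f$. Suppose that, at some level $i$ not yet treated, the frequencies of $g$ show at most $\kappa_t$ different $t$-colours. Then Lemma \ref{lem:separation} applies with $\kappa=D\kappa_t$. Replace $g$ by a nonzero part in which the $i$-th coordinate of the frequency lies in one coset of $\Lambda$, and hence in one sector. Applying Lemma \ref{lem:separation}(b) on each line in direction $i$, we see that the weight grows by a factor at most $1/(1-4/h)$.

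Repeat this as long as possible. The final word satisfies $\wt(g)\leq2\wt(f)<\eps$, so by \eqref{eq:pure} some level $i$ was never treated. Thus we can choose $\kappa_t$ values of $j_i$, with distinct $t$-colours, which occur in $\spec g$. Let $g'$ be the part of $g$ on which $j_i$ takes one of these values. On every line in direction $i$ on which $g'$ is nonzero, $g$ restricts to a nonzero word of $\C(\Omega_i)$. Hence
\[
\wt(g')\leq\wt(g)/\eps<(\eps/2)^{t-1}.
\]
By induction, $\col_{\mathbf i'}(\spec g')$ contains a $(t-1)$-tree for some $\mathbf i'\in I^{t-1}$. At least $\kappa_t/b^k=w_t$ of the words $g'$ share the same $\mathbf i'$, and we take $\mathbf i=(i,\mathbf i')$.
\end{proof}

\begin{lemma}\label{lem:notree}
Fix a sequence $\mathbf i$ of $t\leq k$ levels, and select each tuple of colours independently with probability $e^{-\lambda_0}$. Then the selected tuples contain a $t$-tree with probability at most $e^{-\lambda_t}$.
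\end{lemma}

\begin{proof}
Tuples with different first entries are selected independently. By induction and \eqref{eq:treeparam}, the probability is at most $(P_t^De^{-\lambda_{t-1}})^{w_t}\leq e^{-\lambda_t}$.
\end{proof}

\begin{proposition}\label{prop:erasures}
For every interval $V$ of levels there is a random invariant set $Z\subseteq G_V$ with the following properties.
\begin{enumerate}
\item[(a)] Each frequency belongs to $Z$ with probability at most $m^{-3}$.
\item[(b)] For every $A\subseteq G_V$ of density at most $1/h$, we have $\Pr\big[\F^A\cap\C(\Theta_V\setminus Z)\neq0\big]\leq e^{-s^4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Renumber the levels of $V$ as $1,\dots,v$, and put $z=m^{-k-4}$ and $\alpha=(\eps/2)^k$. Let $1\leq i<v$, $I=\{1,\dots,i\}$ and $J=V\setminus I$. For every $\mathbf i\in I^k$ and every tuple of colours $\mathbf c$, choose an independent $z$-random subset $Z_{i,\mathbf i,\mathbf c}$ of $\Omega_J$. Define
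\[
Z_i=\{j\in G_V\mid j_J\in Z_{i,\mathbf i,\col_{\mathbf i}(j_I)}\text{ for some }\mathbf i\in I^k\},\qquad Z=Z_1\cup\dots\cup Z_{v-1}.
\]
The set $Z$ is invariant, and (a) holds because $b^{k+1}z\leq m^{-3}$.

\emph{Step 1: peeling the erasure pattern.} An \emph{$i$-fibre} of a subset of $G_V$ is obtained by fixing the coordinates after the $i$-th one. We view it as a subset of $G_{\{1,\dots,i\}}$. Starting from $A_0=A$, we define sets $A_{i-1}\supseteq A_i'\supseteq A_i$, for $1\leq i\leq v$, such that the nonempty $i$-fibres of $A_i$ have density at least $\alpha$. This last condition is trivial for $i=0$.

To get $A_i'$, delete from $A_{i-1}$ the $i$-fibres in which the $i$-th coordinate takes fewer than $\eps n_i$ values. Since $\delta(\Omega_i)\geq\eps$, every word of $\C(\Theta_V)$ supported in $A_{i-1}$ is supported in $A_i'$. To get $A_i$, delete from $A_i'$ the $i$-fibres of density less than $\alpha$.

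The nonempty $i$-fibres of $A_i'$ have density at least $\alpha\eps$. So the projection $Y_i$ of $A_i'$ to the coordinates after the $i$-th one has density at most $1/(h\alpha\eps)\leq m^{4-5k}$. For $i=v$ the projection is a subset of a single point, and therefore $A_v'$ is empty.

Let $E_i$ be the space of words in $\C(\Theta_V)$ which are supported in $A_i'$ and whose spectra miss $Z_i\cup\dots\cup Z_{v-1}$. Then $E_v=0$, and $E_1$ is the space in (b). We claim that
\begin{equation}\label{eq:round}
\Ex\dim E_i\leq\Ex\dim E_{i+1}+b^ke^{-\lambda_k}|G_V|\qquad\text{for }1\leq i<v .
\end{equation}
This gives $\Ex\dim E_1\leq b^{k+1}e^{s^2-s^5}\leq e^{-s^4}$, and (b) follows.

\emph{Step 2: comparison with a simpler random system.} Fix $i<v$, with $I$ and $J$ as above, and condition on $Z_{i+1},\dots,Z_{v-1}$. Let $E$ be the space of words in $\C(\Theta_V)$ which are supported in $A_i'$ and whose spectra miss these sets. Then $E\cap\F^{A_i}=E_{i+1}$.

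For a pair $\nu=(\mathbf i,\mathbf c)$, let $\phi_\nu(f)$ be the tuple of the components $f_\chi$, where $\chi\in G_I$ and $\col_{\mathbf i}(\chi)=\mathbf c$. These components lie in $\F^{Y_i}\cap\C(\Omega_J)$. The space $E_i$ is cut out in $E$ by one independent random condition for each $\nu$, namely that the spectra in $\phi_\nu(f)$ miss $Z_{i,\mathbf i,\mathbf c}$. We have $z/(m^{4-5k}+b\eta)\geq\lambda_0$. So Corollary \ref{cor:thinning}, applied to $\phi_\nu(E')$, shows that this condition cuts any fixed subspace $E'\subseteq E$ down to expected dimension at most
\[
\dim(E'\cap\ker\phi_\nu)+e^{-\lambda_0}\dim\phi_\nu(E')=(1-e^{-\lambda_0})\dim(E'\cap\ker\phi_\nu)+e^{-\lambda_0}\dim E'.
\]
The right-hand side is the expected dimension under a different random condition: with probability $e^{-\lambda_0}$ we declare $\nu$ \emph{free} and impose nothing, and otherwise we impose $\phi_\nu(f)=0$. Replace the conditions one at a time, each time conditioning on all the others. We obtain $\Ex\dim E_i\leq\Ex\dim\widetilde E$, where $\widetilde E$ is the subspace of $E$ cut out by the new independent conditions.

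\emph{Step 3: the simpler system.} By Lemma \ref{lem:notree}, with probability at least $1-b^ke^{-\lambda_k}$ there is no $\mathbf i\in I^k$ for which the tuples $\mathbf c$ with $(\mathbf i,\mathbf c)$ free contain a $k$-tree. Assume this, and let $f(\cdot,y)$ be a nonzero slice of a word $f\in\widetilde E$, with $y\in G_J$. Its spectrum lies in $\Sigma_I$. For each of its frequencies $\chi$ we have $f_\chi\neq0$, so $(\mathbf i,\col_{\mathbf i}(\chi))$ is free for every $\mathbf i$. By Lemma \ref{lem:tree}, the slice has weight at least $\alpha$. Hence $f$ is supported in $A_i$, that is, $\widetilde E\subseteq E_{i+1}$. In the remaining case we use $\dim\widetilde E\leq|G_V|$. This proves \eqref{eq:round}.
\end{proof}

\section{The bound on the minimum distance}\label{sec:distance}

The failure probability in Proposition \ref{prop:erasures} is still much too large for a union bound over all sets $A$. The next result shows that only few of these sets have to be considered.

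Let $U$ and $V$ be disjoint intervals of levels. For every orbit $O\subseteq\Omega_U$, take an independent copy $Z_O\subseteq G_V$ of the random set of Proposition \ref{prop:erasures}. Define the invariant set
\[
Z_{U,V}=\bigcup_OO\times Z_O\subseteq G_U\times G_V,
\]
and define $Z_{V,U}\subseteq G_U\times G_V$ in the same way, with the roles of $U$ and $V$ exchanged.

\begin{proposition}\label{prop:product}
With probability at least $1-e^{-s}$ the following holds. If $f$ is a nonzero word with spectrum in $(\Theta_U\times\Theta_V)\setminus(Z_{U,V}\cup Z_{V,U})$, then the projection of the support of $f$ to at least one of $G_U$ and $G_V$ has density greater than $1/h$.
\end{proposition}

\begin{proof}
Suppose that $f$ violates the conclusion. Let $T_U$ and $T_V$ be the projections of $\spec f$ to the two factors. At the cost of a factor $2$ in the probability, we may assume that $t=|T_U|\geq|T_V|$.

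Let $A$ be the projection of the support of $f$ to $G_V$. It is the union of the supports of the components $f_\chi$, which lie in $\C(T_V)$. Therefore $A$ is also the union of the supports of the words in $W=\C(T_V)\cap\F^A$. The space $W$ is cut out in $\C(T_V)$ by the vanishing at no more than $t$ points. So $A$ is determined by at most $t$ frequencies and at most $t$ points. It thus belongs to a family of at most $(|G_V|+1)^{2t}\leq e^{3s^2t}$ sets, and this family does not depend on the random choices.

On the other hand, $T_U$ meets at least $\lceil t/s\rceil$ orbits $O$, because $|\Gamma_U|\leq s$. For each of them, $\F^A\cap\C(\Theta_V\setminus Z_O)$ contains a nonzero component of $f$. For a fixed $A$ of density at most $1/h$, these events are independent, and each has probability at most $e^{-s^4}$. There are at most $e^{s^2}$ orbits. So the probability that such an $f$ exists is at most
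\[
2\sum_{t\geq1}e^{3s^2t}\big(e^{s^2-s^4}\big)^{\lceil t/s\rceil}\leq e^{-s}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:layer}
There is an absolute constant $C_0$ such that, for all $s$ sufficiently large in terms of $q$, there is a set $S\subseteq\Z_{n_1\cdots n_b}$ which is a union of orbits of size $r$ under multiplication by $q^s$, has density at least $1-1/m$, and satisfies
\[
\delta(S)\geq\exp\big(-C_0(\log m)^3\big).
\]
\end{theorem}

\begin{proof}
Halve the interval $\{1,\dots,b\}$ repeatedly. This gives a binary tree of intervals, of depth $\lceil\log_2b\rceil$, whose leaves are the single levels. For each internal node, with halves $U$ and $V$, choose the random sets $Z_{U,V}$ and $Z_{V,U}$. For a node $I$, let $S_I$ be the set of $j\in\Theta_I$ such that $j_{U\cup V}\notin Z_{U,V}\cup Z_{V,U}$ for every internal node $U\cup V\subseteq I$. Let $S$ be the set associated with the root. It is an invariant subset of $\Omega_{\{1,\dots,b\}}$, on which all orbits have size $r$.

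Each frequency is removed by the random sets with probability at most $2bm^{-3}\leq2m^{-2}$. By Markov's inequality, $S$ has density at least $1-7m^{-2}$ with probability at least $1/2$. Since $be^{-s}<1/2$, we can fix a choice for which, in addition, the conclusion of Proposition \ref{prop:product} holds at every internal node.

Let $I=U\cup V$ be an internal node, and let $f\in\C(S_I)$ be nonzero. Suppose, for instance, that the projection of its support to $G_V$ has density greater than $1/h$. The nonzero slices $f(\cdot,y)$, for $y\in G_V$, belong to $\C(S_U)$. The other case is symmetric, and hence
\[
\delta(S_I)\geq\min\big(\delta(S_U),\delta(S_V)\big)/h .
\]
At the leaves we have $\delta(S_I)\geq\eps$. Thus $\delta(S)\geq\eps h^{-\lceil\log_2b\rceil}$, and \eqref{eq:param} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a large integer $s_0$. Given $s_t$, apply Theorem \ref{thm:layer} with $s=s_t$. Call $S_t$ the resulting set and $r_t$ the size of its orbits, and put $s_{t+1}=s_tr_t$ and $m_t=\log s_t$. Since $e^{D/2}\leq r\leq s$, there is an absolute constant $c>0$ such that
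\begin{equation}\label{eq:growth}
m_t\Big(1+\frac{c}{(\log m_t)^2}\Big)\leq m_{t+1}\leq2m_t .
\end{equation}
Let $S_{-1}$ be the set of units modulo $N(s_0)$. Its orbits under $q$ have size $s_0$, its density is at least $1-s_0^{-1/2}$, and $\delta(S_{-1})\geq1/N(s_0)$.

The order of $q$ modulo a prime factor of the modulus of $S_t$, for $t\geq0$, lies in $(s_t,s_{t+1}]$. So the moduli of the sets $S_{-1},S_0,S_1,\dots$ are pairwise coprime. Fix $\nu\geq1$, and apply Lemma \ref{lem:concat} repeatedly to $S_\nu,S_{\nu-1},\dots,S_{-1}$. We obtain a $q$-closed set, and hence a cyclic code $\C$ over $\F_q$, whose length $n$ is the product of the moduli. It satisfies
\[
\frac{\dim\C}{n}\geq1-s_0^{-1/2}-\sum_{t\geq0}\frac1{m_t},\qquad\frac{\distance_H(\C)}{n}\geq\frac{\exp\big(-(\nu+1)C_0(\log m_\nu)^3\big)}{N(s_0)} .
\]

By \eqref{eq:growth} we have $m_{t+1}-m_t\geq\sqrt{m_t}$, which gives $1/m_t\leq6(m_t^{-1/2}-m_{t+1}^{-1/2})$. So the rate is at least $1-s_0^{-1/2}-6m_0^{-1/2}$, and this tends to $1$ as $s_0\to\infty$. Again by \eqref{eq:growth}, $\nu=O((\log m_\nu)^3)$. Finally, $\log n\geq\sqrt{s_\nu}$ by Lemma \ref{lem:arith}, so that $m_\nu\leq2\log\log n$. For each $s_0$, choose $\nu$ so large that $N(s_0)\leq\exp((\log m_\nu)^6)$. Letting $s_0\to\infty$ proves the theorem.
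\end{proof}

The same parameters are available in the setting of \cite{ALN}. Let $F/K$ be an extension of finite fields of degree $\mu$, and let $\sigma$ generate its Galois group. For $n$ divisible by $\mu$, a skew cyclic code of length $n$ is a left ideal of $F[x;\sigma]/(x^n-1)$.

\begin{corollary}
For every such $F$ and $\sigma$ there is a sequence of skew cyclic codes whose rate tends to $1$ and whose minimum Hamming distance is at least $n\exp(-O((\log\log\log n)^6))$.
\end{corollary}

\begin{proof}
Let $g\in K[x]$ generate a cyclic code of length $n$ given by Theorem \ref{thm:main}. Then $g(x^\mu)$ is a central divisor of $x^{\mu n}-1$ in $F[x;\sigma]$. The skew cyclic code it generates is obtained by extending scalars to $F$ and interleaving $\mu$ copies. Neither operation changes the rate or the minimum distance.
\end{proof}

\section{Conclusions and open problems}\label{sec:conclusion}

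We have shown that, over every finite field, cyclic codes of rate tending to one can come within a factor $\exp(O((\log\log\log n)^6))$ of linear distance. The proof uses no unproved hypothesis on primes. It is probabilistic, the lengths it produces are extremely large, and we have not tried to optimize the exponent $6$.

The argument does not give asymptotically good cyclic codes. Its starting point is the bound $\delta(\Omega_i)\geq\eps$, which is imposed separately at each of the $b$ levels. In order to keep the rate bounded away from zero, $\eps$ must be $O(1/b)$, and $b$ grows with the length. This suggests an intermediate goal.

\begin{problem}
Are there cyclic codes over a fixed finite field with positive rate and distance $n/(\log\log n)^{O(1)}$? Is distance of larger order than $n/\log\log n$ possible?
\end{problem}

The bounds of BCH type come with explicit sets of zeros, and the BCH bound comes with a decoding algorithm. Our codes have neither.

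\begin{problem}
Can the parameters of Theorem \ref{thm:main} be reached by explicit cyclic codes which are decodable in polynomial time?
\end{problem}

\end{document}
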